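\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Afr}{\mathfrak{A}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\hist}{\mathbf{h}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\res}{\upharpoonright}

\begin{document}

\title[Universal Models for All Countable Theories]{Universal Models for All Countable Theories \\ at the Successor of a Regular Cardinal}
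\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that \textsf{CH} and $2^{\omega_1} = \omega_3$ are consistent with the statement that every countable complete first-order theory has a universal model of size $\omega_2$. By a theorem of Kojman and Shelah, the analogous statement one cardinal lower is false. Our result holds at the successor of any regular uncountable cardinal, and provides universal groups, Boolean algebras, compact spaces, and Banach spaces there.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a complete first-order theory with infinite models and let $\lambda > |T|$. A model of $T$ of size $\lambda$ is \emph{universal} if every model of $T$ of size at most $\lambda$ embeds elementarily into it. Such a model always exists when $2^{<\lambda} = \lambda$ (\cite[Section 5.1]{CK}). The problem of which theories can have one when $2^{<\lambda} > \lambda$ is a long-standing part of Shelah's program for classifying unstable theories (see \cite{dzamonja}). Shelah proved that the failure of \textsf{CH} is consistent with a universal linear order of size $\omega_1$ (\cite{sh100}) and with a universal graph of size $\omega_1$ (\cite{sh175}). He later obtained universal graphs in larger cardinals (\cite{sh175a}), and Mekler \cite{mekler} extended this to relational classes with a higher-dimensional amalgamation property.

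Kojman and Shelah \cite{KS} showed that in most regular cardinals such results cannot extend to all theories. They found a countable complete theory which has a universal model of size $\omega_1$ iff \textsf{CH} holds (\cite[Theorem 1.6]{KS}). They also proved that there is no universal linear order of regular size $\lambda$ if $\mu^+ < \lambda < 2^\mu$ for some $\mu$ (\cite[Theorem 3.10]{KS}), and deduced the same for all theories with the strict order property. Related results for groups are in \cite{sh1029}. Among the regular cardinals $\lambda$ with $2^{<\lambda} > \lambda$, these theorems leave open only the successors $\lambda = \kappa^+$ with $\kappa$ uncountable and $2^{<\kappa} \le \lambda < 2^\kappa$. The first of these is $\omega_2$. When $\kappa = \kappa^{<\kappa}$, Shelah \cite{sh457} and D\v{z}amonja and Shelah \cite{DS} forced small universal \emph{families} of models of size $\kappa^+$ for several further classes. Consistency results in these cardinals for triangle-free graphs and for the theory $T_{\mathrm{feq}}$ of parametrized equivalence relations are named as a goal in the introduction of \cite{sh1164}.

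We show that for regular uncountable $\kappa$, all countable theories can have universal models of size $\kappa^+ < 2^\kappa$ at the same time.

\begin{maintheorem}
Assume \textsf{GCH}. Let $\kappa$ be a regular uncountable cardinal, let $\lambda = \kappa^+$, and assume $\Box_\lambda$. Then there is a $\kappa$-closed forcing which preserves all cardinals and forces the following: $\kappa^{<\kappa} = \kappa$, $2^\kappa = \kappa^{++}$, and every complete theory with infinite models in a language of size less than $\kappa$ has a universal model of size $\kappa^+$.
\end{maintheorem}

The hypotheses hold in $L$. So if \textsf{ZFC} is consistent, then no countable theory provably plays the role at $\omega_2$ which the theory of Kojman and Shelah plays at $\omega_1$. Their theorem shows that $\kappa$ has to be uncountable. The bound on the language is also optimal, since the theory of $\kappa$-many independent unary predicates has $2^\kappa$-many types. In Corollary \ref{applications} we deduce that the extension contains a universal group, Boolean algebra, and partial order of size $\kappa^+$, a universal compact space of weight $\kappa^+$, and an isometrically universal Banach space of density $\kappa^+$.

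Our forcing is based on Krueger's iteration for the principle $(B)$, which is related to the higher Baumgartner's axiom (\cite{krueger}). We take two ideas from that work. The iteration starts by adding an auxiliary object with small conditions, and the undecided part of that object above a model is used to reconcile a condition with a condition inside the model. And $\lambda$ is preserved by side conditions of size $\kappa$ from a family which is fixed beforehand using $\Box_\lambda$. Such families go back to Mitchell \cite{mitchell}, and side conditions in iterations to Neeman \cite{neeman}. We also use the device, from the constructions of universal graphs in \cite{sh175,sh175a,mekler}, of placing the image of an element beyond a model which contains that element. Trees of approximations to a model appear in \cite{sh457,DS}, and a generic universal object is combined with side conditions in the work of Ben-Neria, Kivim\"aki, Magidor, and V\"a\"an\"anen on Aronszajn trees (\cite{BKMV}).

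Three further ideas are needed to handle arbitrary theories. First, our auxiliary object is a tree of types, and each structure is embedded along a single branch. The branches are amalgamated into one model only after the forcing, so no amalgamation property beyond that of elementary maps is required. Second, the points on a branch which the embedding does not use are matched with nonstandard elements of a fixed saturated extension of the structure. Third, the structure to be embedded may be defined from the tree itself. We therefore amalgamate two conditions by a recursion upward through $\lambda$, deciding each part of the structure before we fix the part of the tree which receives it.

\section{Small Structures}

We assume the hypotheses of the Main Theorem throughout. A set is \emph{small} if it has size less than $\kappa$. Let $S = \{ \xi < \lambda : \cf(\xi) = \kappa \}$.

For each infinite cardinal $\nu < \kappa$, fix a relational language $\Lcal_\nu \in H(\kappa)$ consisting of $<$ and $\nu$-many further symbols of each finite arity. Unless we say otherwise, structures and types are in one of these languages. When we write that one structure or type extends another, we mean in particular that their languages agree.

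\begin{defn}
Let $d$ be an element, other than the least, of a structure in which $<$ is a linear order. For a finite set $\Delta$ of formulas $\varphi(v,\bar w)$, we say that $d$ is \emph{$\Delta$-reflecting} if whenever $\varphi \in \Delta$, $\bar w$ lies below $d$, and $\exists v \, \varphi(v,\bar w)$ holds, there is a witness below $d$. We say that $d$ is \emph{reflecting} if it is $\Delta$-reflecting for all $\Delta$.
\end{defn}

Thus $d$ is reflecting iff the elements below $d$ form an elementary substructure, and this is expressed by a set of formulas.

\begin{defn}
A \emph{piece} is a structure $\afr$ whose universe $a$ is a small subset of $\lambda$ containing $0$, in which $<$ is the usual order, and in which for every finite $\Delta$ there is a $\Delta$-reflecting element above any given element. We also count the empty structure as a piece, and as an elementary substructure of every structure.
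\end{defn}

We write $a$ and $b$ for the universes of $\afr$ and $\bfr$. Since $\lambda$ is regular, any small elementary substructure of a structure $(\lambda,<,\ldots)$ is a piece. Pieces are closed under elementary substructures and under unions of small elementary chains.

\begin{lemma} \label{star}
The structure consisting of $\lambda$ and all finitary relations on it has an elementary extension $\lambda^*$ such that, writing $X^*$ for the interpretation of a relation $X$:
\begin{enumerate}
\item every small, finitely satisfiable set of formulas with parameters in $\lambda^*$ is satisfiable;
\item every $x \in \lambda^*$ is in $a^*$ for some small $a \subseteq \lambda$;
\item if $X \subseteq \lambda$ and $|X| \le \kappa$, then $|X^*| \le \kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Build a continuous elementary chain $\langle W_i : i \le \kappa \rangle$ starting with the given structure, where $W_{i+1}$ is the ultrapower of $W_i$ by a regular ultrafilter on $|i| + \omega$. Let $\lambda^* = W_\kappa$. A finitely satisfiable set of at most $|i|+\omega$ formulas over $W_i$ is satisfied in $W_{i+1}$, which gives (1). We get (2) and (3) for each $W_i$ by induction. For (2), if $f(j) \in a_j^{W_i}$ for all $j$, then $[f] \in (\bigcup_j a_j)^{W_{i+1}}$. For (3), use $\kappa^{<\kappa} = \kappa$.
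\end{proof}

Fix such a $\lambda^*$, and note that $|\lambda^*| = \lambda$. By an \emph{ordinal} of $\lambda^*$ we mean a member of $\lambda$. For a piece $\afr$, let $\afr^*$ be the structure on $a^*$ with the starred relations. For $d \in \lambda^*$, let $\afr|d$ be the substructure of $\afr$ on $\{ \alpha \in a : \alpha < d \}$.

\begin{lemma} \label{star facts}
Let $\afr$ and $\bfr$ be pieces.
\begin{enumerate}
\item $\afr \prec \afr^*$, the structure $\afr^*$ is $\kappa$-saturated, and $\afr \prec \bfr$ implies $\afr^* \prec \bfr^*$.
\item If $x \in a^*$ and $\delta < \lambda$, then $x < \delta$ iff $x \in (a \cap \delta)^*$. Moreover, $x \in \{ \alpha \in a : \alpha \le x \}^*$.
\item If $d$ is reflecting in $\afr^*$, then $\afr|d \prec \afr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) and the first part of (2) follow from elementarity and Lemma \ref{star}(1). For the second part of (2), apply the first part to the least ordinal $\delta > x$, which exists by Lemma \ref{star}(2). For (3), the least witness in $\afr$ to a formula with parameters in $\afr|d$ is also its least witness in $\afr^*$, and so it is below $d$.
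\end{proof}

\section{Adding the Tree of Types}

In this section we refer to ordinals $t < \lambda$ as \emph{nodes}. Since $\lambda^{<\lambda} = \lambda$, we can assign to each node $t$ a sequence $\ell_t \in {}^{<\lambda}\lambda$ of length at most $t$ and an ordinal $\beta_t \le t$ so that every pair in ${}^{<\lambda}\lambda \times \lambda$ equals $(\ell_t,\beta_t)$ for unboundedly many $t$. Write
$$
s \sqsubset t \iff s < \beta_t \text{ and } \ell_s \subseteq \ell_t .
$$
This relation is transitive and implies $s < t$. The \emph{points of $t$} are the pairs $(t,i)$ for $i < \kappa$. We use points as variables, and let $d_t = (t,0)$.

\begin{defn} \label{C}
A condition in $\C$ is a tuple $c = (K_c, \lhd_c, P_c, \langle \Gamma^c_t : t \in K_c \rangle)$ such that:
\begin{enumerate}
\item $K_c$ is a small set of nodes, and $\lhd_c$ is a strict partial order on $K_c$, contained in $\sqsubset$, in which the predecessors of each node form a chain;
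\item $P_c$ is a small subset of $K_c \times \kappa$ which contains $d_t$ for all $t \in K_c$;
\item $\Gamma^c_t$ is a complete type in the variables $P^t_c = \{ (s,i) \in P_c : s \unlhd_c t \}$, and $s \lhd_c t$ implies $\Gamma^c_s \subseteq \Gamma^c_t$;
\item $\Gamma^c_t$ says that $<$ is a linear order, that $d_t \le u$ for all points $u \in P_c$ of $t$, and that $u < d_t$ for all other $u \in P^t_c$;
\item if $t$ has a predecessor, then $\Gamma^c_t$ says that $d_t$ is reflecting.
\end{enumerate}
Let $c' \le c$ if $K_c \subseteq K_{c'}$, ${\lhd_c} \subseteq {\lhd_{c'}}$, $P_c \subseteq P_{c'}$, and $\Gamma^c_t \subseteq \Gamma^{c'}_t$ for all $t \in K_c$.
\end{defn}

Observe that incomparable nodes may become comparable in an extension. The forcing $\C$ has size $\lambda$, and the componentwise union of a small descending sequence is a condition. If $W \subseteq K_c$ is downwards closed under $\lhd_c$, then restricting all components to $W$ gives a condition $c \res W$. Let $c|\xi = c \res (K_c \cap \xi)$.

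\begin{lemma} \label{C amalgamation}
Let $c \in \C$, let $W \subseteq K_c$ be downwards closed, and suppose that $c' \le c \res W$ and $K_{c'} \cap K_c = W$. Then there is $c'' \le c, c'$ such that $K_{c''} = K_c \cup K_{c'}$, the set $K_{c'}$ is downwards closed in $c''$, and $c'' \res K_{c'} = c'$.
\end{lemma}

\begin{proof}
Starting from $c'$, add the nodes $t \in K_c \setminus W$ in increasing order, each with the points it has in $c$. If $t$ has no $\lhd_c$-predecessor, then give it no predecessor and keep its type. Otherwise, let its predecessors be the nodes which, in the order built so far, are at or below some $s \lhd_c t$. They form a chain, and each of them is $\sqsubset t$.

Let $\Gamma$ be the union of the types of these predecessors. Then $\Gamma$ and $\Gamma^c_t$ agree on their common variables $Q = \{ (s,i) \in P_c : s \lhd_c t \}$. Realize $\Gamma^c_t$ in a $\kappa$-saturated structure. The elements below the value of $d_t$ form an elementary substructure containing the values of $Q$. Hence $\Gamma$ is finitely satisfiable over these values by elements below the value of $d_t$, and by saturation it is realized by such elements. Give $t$ the type of the combined assignment.
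\end{proof}

\section{The Single Embedding}

We next describe approximations to an embedding of a structure on $\lambda$ into a branch of the generic tree. They are written in the reverse direction, from points to elements. Fix a function $g : \lambda \to \lambda$, a small set $I \subseteq S$, and a set $Z \subseteq \lambda$. We assume that every $\delta \in I$ is \emph{rich for $g$}. This means that for each $\eta < \delta$ there are unboundedly many $t < \delta$ with $\ell_t = g \res \eta$ and $\beta_t = \eta$. Note that $\lambda$ itself has this property.

\begin{defn} \label{chart}
A \emph{$(g,I,Z)$-chart over $c \in \C$} is a pair $(\afr,e)$ such that:
\begin{enumerate}
\item $\afr$ is a piece, $e$ is a function from a subset of $P_c$ into $a^*$, and $a \subseteq \ran(e)$;
\item the set $C_e$ of nodes which have a point in $\dom(e)$ is a $\lhd_c$-chain, and for all $t \in C_e$, we have that $\ell_t \subseteq g$, $d_t \in \dom(e)$, and $e$ satisfies in $\afr^*$ every formula of $\Gamma^c_t$ whose free variables are in $\dom(e)$;
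\item if $u$ is a point of $t$ and $e(u)$ is an ordinal, then there is $\zeta \in Z$ with $e(u) < \zeta \le t$;
\item if $e(d_t)$ is a nonzero ordinal $\delta$, then $\delta \in I$, $\beta_t = \delta$, and $\ell_t = g \res \delta$, and in this case we call $t$ the \emph{exit node for $\delta$};
\item for all $\delta \in I$, either $a \cup C_e \subseteq \delta$ or $C_e$ contains an exit node for $\delta$.
\end{enumerate}
The chart is \emph{full} if $P^t_c \subseteq \dom(e)$ for all $t \in C_e$.
\end{defn}

The \emph{values at $t$} are the values of $e$ on points of $t$. If $s < t$ are in $C_e$, then the values at $s$ are less than $e(d_t)$, and $e(d_t)$ is the least value at $t$. So points with the same value belong to the same node. For the least node $t$ of $C_e$ we have $e(d_t) = 0$, and for every other node $e(d_t)$ is reflecting in $\afr^*$. By (3), if $C_e \subseteq \xi$ then $a \subseteq \xi$.

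A chart remains a chart when $c$ is extended, when $Z$ is enlarged, and when we add to $I$ an ordinal $\delta$ with $C_e \subseteq \delta$. The pair $(\emptyset,\emptyset)$ is always a chart.

For $\xi \le \lambda$, let $e|\xi$ be the restriction of $e$ to the points of nodes less than $\xi$. Let $\afr_{<\xi}$ be the substructure of $\afr$ on the set $a_{<\xi}$ of ordinals in the range of $e|\xi$.

\begin{lemma} \label{chart facts}
Let $(\afr,e)$ be a $(g,I,Z)$-chart over $c$.
\begin{enumerate}
\item If $\delta \in I$, then $\delta \notin C_e$, and a value at $t$ is less than $\delta$ iff $t < \delta$.
\item For all $\xi$, we have $\afr_{<\xi} \prec \afr$ and $\ran(e|\xi) \subseteq (a_{<\xi})^*$. If $t \in C_e$ and $e(d_t)$ is not an ordinal, then $e(d_t) \in (a_{<t})^*$.
\item If $\delta \in I$, then $\afr_{<\delta} = \afr|\delta$, and $(\afr|\delta, e|\delta)$ is a $(g, I \cap \delta, Z \cap \delta)$-chart over $c|\delta$.
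\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear if $a \cup C_e \subseteq \delta$. Otherwise let $t_0$ be the exit node for $\delta$. Then $t_0 > \delta$ by Definition \ref{chart}(3), and the predecessors of $t_0$ are less than $\beta_{t_0} = \delta$. So for $t \in C_e$, we have $t < \delta$ iff $t \lhd_c t_0$ iff the values at $t$ are less than $e(d_{t_0}) = \delta$.

(2) We may assume that $t = \min(C_e \setminus \xi)$ exists. As $a \subseteq \ran(e)$, we have $\afr_{<\xi} = \afr|e(d_t)$. Now apply Lemma \ref{star facts}(2, 3). Statement (3) follows from (1) and (2).
\end{proof}

The next two lemmas are the two halves of a back-and-forth argument.

\begin{lemma} \label{back}
Let $(\afr,e)$ be a chart over $c$. Then there is $e' \supseteq e$ such that $(\afr,e')$ is a full chart over $c$ and $C_{e'}$ is the downwards closure of $C_e$. If $d$ is reflecting in $\afr^*$ and is above all values of $e$, then $e'$ can be chosen with all values below $d$.
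\end{lemma}

\begin{proof}
The type $\bigcup \{ \Gamma^c_t : t \in C_e \}$ is finitely satisfiable in $\afr^*$ by extensions of $e$, and if $d$ is given, by extensions with values below $d$. Let $e'$ realize it, using saturation. Clauses (1), (2), and (5) of Definition \ref{chart} are clear. A new point with an ordinal value has the same value as an old point, and hence belongs to the same node. This gives (3). Such a point is not of the form $d_t$, since $d_t \in \dom(e)$ for $t \in C_e$. This gives (4).
\end{proof}

\begin{defn}
A piece $\bfr$ is \emph{ready for $(I,Z)$} if:
\begin{enumerate}
\item every $\delta \in I$ with $b \not\subseteq \delta$ is in $b$ and is reflecting in $\bfr$;
\item for all $\alpha \in b$ there is $\zeta \in Z$ such that $\alpha < \zeta$ and $(\alpha,\zeta] \cap I = \emptyset$.
\end{enumerate}
\end{defn}

By Lemma \ref{chart facts}(1), the piece of a chart is ready, and the witnesses for (2) can be taken from Definition \ref{chart}(3). If $\bfr$ is ready and $\bfr|d \prec \bfr$, then $\bfr|d$ is ready.

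\begin{lemma} \label{forth}
Let $(\afr,e)$ be a full $(g,I,Z)$-chart over $c$. Suppose that $\afr \prec \bfr$ and $\bfr$ is ready for $(I,Z)$. Then there are $c' \le c$ and $e' \supseteq e$ such that $(\bfr,e')$ is a full $(g,I,Z)$-chart over $c'$ and $K_{c'} = K_c \cup C_{e'}$. If $a$ is cofinal in $b$, then every node in $C_{e'}$ is at or below a node in $C_e$, and every value of $e'$ is at or below a value of $e$.
\end{lemma}

\begin{proof}
For $\alpha \in b \setminus a$, let $\hat\alpha$ be the least member of $I \cup \{ \lambda \}$ greater than $\alpha$. Call $\alpha$ \emph{inner} if $a \cap (\alpha,\hat\alpha) \ne \emptyset$. By Definition \ref{chart}(5), inner ordinals are not in $I$. For $\delta \in I \cup \{ \lambda \}$, let $B_\delta$ be the set of $\alpha \in b \setminus a$ which are not inner and satisfy $\hat\alpha = \delta$.

We first place the inner ordinals. Let $\alpha$ be inner, let $\alpha^+ = \min(a \setminus \alpha)$, and let $t$ be the node at which $\alpha^+$ is a value. Since $\alpha^+ \notin I \cup \{ 0 \}$, we have $e(d_t) < \alpha^+$. So $e(d_t) \in (a \cap \alpha^+)^* = (a \cap \alpha)^*$, and therefore $e(d_t) < \alpha < \alpha^+$. Assign the value $\alpha$ to an unused point of $t$.

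Now go through the ordinals $\delta$ with $B_\delta \ne \emptyset$ in increasing order. For each we choose a new node $t_\delta < \delta$ and an element $x_\delta \in b^*$. We then assign $x_\delta$ to $d_{t_\delta}$ and the members of $B_\delta$ to other points of $t_\delta$. Let $\gamma = \min(B_\delta)$. Then $B_\delta = b \cap [\gamma,\delta)$, we have $a \cap \delta \subseteq \gamma$, and all members of $b \cap \gamma$ have already been assigned.

If $\gamma \in I \cup \{ 0 \}$, let $x_\delta = \gamma$. In this case all nodes used and all values assigned so far are less than $\gamma$, by Definition \ref{chart}(5) and the fact that $\gamma \notin a$.

Suppose that $\gamma \notin I \cup \{ 0 \}$, and consider a value $y < \delta$ assigned so far. Either $y \in (a \cap \delta)^*$, or $y$ is an inner ordinal below a member of $a \cap \delta$, or $y$ is less than some $\delta' \in I \cap \gamma$. Now $\afr|\delta$ is an elementary substructure of $\bfr$, all members of $(a \cap \delta)^*$ are less than $\gamma$, and each such $\delta'$ is reflecting in $\bfr$. So for every finite $\Delta$ there is a $\Delta$-reflecting element of $\bfr^*$ between $y$ and $\gamma$. By saturation, fix a reflecting $x_\delta < \gamma$ above all such $y$. Then $x_\delta$ is not an ordinal, because it is above every member of $b \cap \gamma$.

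If $\gamma \in I$, let $\eta = \gamma$. Otherwise, choose $\eta < \delta$ above $C_e \cap \delta$ and above the new nodes chosen earlier. Using the richness of $\delta$, choose $t_\delta < \delta$ with $\ell_{t_\delta} = g \res \eta$ and $\beta_{t_\delta} = \eta$, so large that $K_c \cap \delta \subseteq t_\delta$ and $Z \cap (\alpha,t_\delta] \ne \emptyset$ for all $\alpha \in B_\delta$. This is possible since $\bfr$ is ready and $\cf(\delta) \ge \kappa$.

Let $e'$ be the resulting assignment and let $C'$ consist of $C_e$ and the nodes $t_\delta$. Every member of $C'$ below $t_\delta$ is less than $\eta$, and so is $\sqsubset t_\delta$. If $C_e \not\subseteq \delta$, then $t_\delta$ is $\sqsubset$ the exit node for $\delta$, which is the least member of $C_e \setminus \delta$. Thus $C'$ is a $\sqsubset$-chain. The values at $t_\delta$ lie in $[x_\delta,\delta)$, the values at smaller nodes are less than $x_\delta$, and the values at larger nodes of $C_e$ are at least $\delta$. Hence we get a condition $c_0$ by ordering $C'$ linearly, taking $\dom(e')$ as the set of points, and taking the types realized by $e'$ in $\bfr^*$. As the given chart is full and $\afr^* \prec \bfr^*$, we have $c_0 \le c \res C_e$. Lemma \ref{C amalgamation} gives $c' \le c$ in which $C'$ is downwards closed and $c' \res C' = c_0$.

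Clauses (1), (2), and (4) of Definition \ref{chart} hold for $(\bfr,e')$ by construction. Clause (3) holds at $t_\delta$ by its choice, and an inner $\alpha$ can use the witness for $\alpha^+$. For (5), let $\delta \in I$. If $b \subseteq \delta$, then $C_e \subseteq \delta$, and $B_{\delta'}$ is empty for all $\delta' > \delta$, so $C' \subseteq \delta$. Otherwise $\delta \in b$. If $\delta \in a$, then $C_e$ has an exit node for $\delta$. If not, then $\delta = \min(B_{\hat\delta})$, and $t_{\hat\delta}$ is an exit node for $\delta$.

Finally, suppose that $a$ is cofinal in $b$. If $B_\delta \ne \emptyset$ then $a \not\subseteq \delta$, so $C_e$ has an exit node for $\delta$. This node is above $t_\delta$, and its value $\delta$ is above the values at $t_\delta$.
\end{proof}

\section{The Definition of the Iteration}

Our side conditions will be pairs $(X,\xi)$, where one should think of $X$ as an initial segment of $M \cap \lambda^+$ and of $\xi$ as $M \cap \lambda$, for a model $M$ of size $\kappa$. They come from the following matrix, which replaces the family of models used in \cite{krueger}.

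\begin{thm}[After Mitchell \cite{mitchell} and Todor\v{c}evi\'{c} \cite{walks}] \label{matrix}
There is a sequence $\vec A = \langle A_{\tau,\xi} : \tau < \lambda^+, \ \xi < \lambda \rangle$ such that, letting $\Xcal_\xi = \{ A_{\tau,\xi} : \tau < \lambda^+ \}$:
\begin{enumerate}
\item for each $\tau$, the sets $A_{\tau,\xi}$ have size at most $\kappa$, increase continuously with $\xi$, and have union $\tau$;
\item if $\sigma \in A_{\tau,\xi}$, then $A_{\sigma,\xi} = A_{\tau,\xi} \cap \sigma$;
\item if $\chi > \lambda^+$ is regular, $N \prec H(\chi)$, $\kappa \subseteq N$, and $\vec A$, $\tau$, and $\xi$ are in $N$, then every member of $\Xcal_\xi$ which is a subset of $N \cap \tau$ is in $N$.
\end{enumerate}
\end{thm}

A proof is given in the appendix. Fix such a sequence, and define $g_\tau : \lambda \to \lambda$ by $g_\tau(\xi) = \ot(A_{\tau,\xi})$.

\begin{lemma} \label{matrix facts}
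\begin{enumerate}
\item $\Xcal_\xi$ is closed under initial segments.
\item If $\xi \le \xi'$, $X \in \Xcal_\xi$, and $X' \in \Xcal_{\xi'}$, then $X \cap X' \in \Xcal_\xi$.
\item If $\delta$ is a limit ordinal and $\sigma \in A_{\tau,\delta}$, then $g_\sigma \res \delta \ne g_\tau \res \delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is immediate from Theorem \ref{matrix}(2). For (2), if $\sigma \in X \cap X'$ then $X \cap \sigma = A_{\sigma,\xi} \subseteq A_{\sigma,\xi'} \subseteq X'$, so $X \cap X'$ is an initial segment of $X$. For (3), choose $\xi < \delta$ with $\sigma \in A_{\tau,\xi}$. Then $g_\sigma(\xi) < g_\tau(\xi)$.
\end{proof}

Fix a large regular cardinal $\chi$. A model $N \prec H(\chi)$ is \emph{suitable} if $|N| = \kappa$, $H(\kappa) \subseteq N$, $N^{<\kappa} \subseteq N$, and $N$ contains as elements $\vec A$, the structure $\lambda^*$, and the sequences $\langle \Lcal_\nu \rangle$ and $\langle (\ell_t,\beta_t) \rangle$. Every member of $H(\chi)$ is in some suitable $N$, and $N \cap \lambda \in S$ for any such $N$.

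By recursion we define forcings $\p_\gamma$ for $\gamma \le \lambda^+$, along with names $\dot\Afr_\tau$ and sets $E_\tau$ and $E'_\tau$ for $\tau < \lambda^+$. Given $\p_\tau$, we let $\dot\Afr_\tau$ be a nice $\p_\tau$-name, supplied by bookkeeping, for a structure with universe $\lambda$ in which $<$ is the usual order. Let $\hist_\tau$ be the pair of sequences $\langle (\p_\sigma,\dot\Afr_\sigma) : \sigma \le \tau \rangle$ and $\langle (E_\sigma,E'_\sigma) : \sigma < \tau \rangle$. Define
\begin{align*}
E_\tau &= \{ N \cap \lambda : N \text{ is suitable and } \hist_\tau \in N \}, \\
E'_\tau &= \{ N \cap \lambda : N \text{ is suitable and } \hist_\tau, E_\tau \in N \}.
\end{align*}
Then $E'_\tau \subseteq E_\tau \subseteq S$, the set $E_\tau$ is unbounded, and its members are rich for $g_\tau$. If $N$ witnesses that $\xi \in E_\tau$, then $N \cap \tau = A_{\tau,\xi}$ by Theorem \ref{matrix}(1). It follows that $\xi \in E'_\sigma$ for all $\sigma \in A_{\tau,\xi}$.

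\begin{defn} \label{iteration}
A condition in $\p_\gamma$ is a tuple $p = (c_p,s_p,R_p,k_p)$ as follows.
\begin{enumerate}
\item $c_p \in \C$, and $k_p$ is a small partial function from $\gamma$ to $2$.
\item $R_p \subseteq \gamma \times \lambda$ is the union of a small family of sets $X \times \{ \xi \}$ with $X \in \Xcal_\xi$, and $(\tau,\xi) \in R_p$ implies $\xi \in E'_\tau$. We write
$$
I_{p,\tau} = \{ \xi : (\tau,\xi) \in R_p \}, \qquad Z_{p,\tau} = \{ \zeta \in E_\tau : A_{\tau,\zeta} \times \{ \zeta \} \subseteq R_p \}.
$$
\item $s_p$ is a function on a small subset of $\gamma$, and each $s_p(\tau) = (\afr_{p,\tau},e_{p,\tau})$ is a nonempty $(g_\tau,I_{p,\tau},Z_{p,\tau})$-chart over $c_p$. For $\tau \notin \dom(s_p)$, we let $(\afr_{p,\tau},e_{p,\tau})$ be the empty chart.
\item For all $\tau < \gamma$, the tuple $p \res \tau = (c_p, s_p \res \tau, R_p \cap (\tau \times \lambda), k_p \res \tau)$ is in $\p_\tau$ and forces that $\afr_{p,\tau} \prec \dot\Afr_\tau$.
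\end{enumerate}
Let $q \le p$ if $c_q \le c_p$, $R_p \subseteq R_q$, $k_p \subseteq k_q$, and for all $\tau < \gamma$, $\afr_{p,\tau} \prec \afr_{q,\tau}$ and $e_{p,\tau} \subseteq e_{q,\tau}$.
\end{defn}

The only purpose of $k_p$ is to add $\lambda^+$-many Cohen subsets of $\kappa$. The set $Z_{p,\tau}$ depends only on $p \res \tau$, and we use this notation for $p \in \p_\tau$ as well. By Theorem \ref{matrix}(2), $I_{p,\tau} \subseteq Z_{p,\tau}$.

The \emph{support} of $p$ is the set of $\tau$ such that $\tau \in \dom(s_p) \cup \dom(k_p)$ or $I_{p,\tau} \ne \emptyset$. It has size at most $\kappa$. So $\p_{\lambda^+}$ is the increasing union of the forcings $\p_\tau$ for $\tau < \lambda^+$, each of which has size $\lambda$. A condition is \emph{full} if all of its charts are full. By Lemma \ref{back}, the full conditions are dense.

\section{Basic Properties of the Iteration}

To verify that a tuple $q$ is a condition, we check its restrictions $q \res \tau$ by induction on $\tau$. The following observation is used without mention. Suppose that $q$ has the same chart and the same set $I$ at $\tau$ as some condition $p$, and that $q \res \tau \le p \res \tau$. Then clauses (3) and (4) of Definition \ref{iteration} hold for $q$ at $\tau$.

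\begin{lemma} \label{closed}
The componentwise union of a small descending sequence in $\p_\gamma$ is a condition which extends every term. So $\p_\gamma$ is $\kappa$-closed.
\end{lemma}

\begin{proof}
At each coordinate, the union of the pieces is a piece which is an elementary extension of each of them, and it is forced to be an elementary substructure of $\dot\Afr_\tau$. Clauses (1)--(4) of Definition \ref{chart} pass to the union. For (5), consider $\delta$ in the union of the sets $I$. Either some term has an exit node for $\delta$, or all of the charts lie below $\delta$.
\end{proof}

\begin{lemma} \label{projection}
Let $\tau < \gamma$ and $p \in \p_\gamma$, and let $q \le p \res \tau$ in $\p_\tau$. Then
$$
p' = (c_q, \ s_q \cup (s_p \res [\tau,\gamma)), \ R_q \cup R_p, \ k_q \cup k_p)
$$
is a condition, $p' \le p$, and $p' \res \tau = q$. Hence $\p_\tau$ is a regular suborder of $\p_\gamma$.
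\end{lemma}

\begin{proof}
At every coordinate $\sigma \ge \tau$, the chart and the set $I$ of $p'$ are those of $p$.
\end{proof}

\begin{prop} \label{cc}
$\p_{\lambda^+}$ is $\lambda^+$-c.c.
\end{prop}

\begin{proof}
Since $\lambda^\kappa = \lambda$, among any $\lambda^+$-many conditions there are two, $p$ and $q$, such that $c_p = c_q$ and at each coordinate in both supports they have the same chart, the same set $I$, and the same value of $k$. The tuple $(c_p, s_p \cup s_q, R_p \cup R_q, k_p \cup k_q)$ agrees at each coordinate with $p$ or with $q$, and is a common extension.
\end{proof}

It follows that every structure on $\lambda$ in an extension by $\p_{\lambda^+}$ has a nice $\p_\tau$-name for some $\tau < \lambda^+$. There are $\lambda^+$-many such names. So we can arrange the bookkeeping in the usual way to ensure that every structure $(\lambda,<,\ldots)$ in the extension is the value of some $\dot\Afr_\tau$.

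\begin{defn}
Let $\gamma < \lambda^+$ and $\theta \in S$.
\begin{enumerate}
\item $\p_\gamma(\theta)$ is the set of $p \in \p_\gamma$ whose support is a subset of $A_{\gamma,\theta}$ and which satisfy $K_{c_p} \subseteq \theta$ and $R_p \subseteq \gamma \times \theta$.
\item Let $p$ be a condition with $A_{\gamma,\theta} \times \{ \theta \} \subseteq R_p$. Then $p[\gamma,\theta]$ is the tuple with components $c_p|\theta$, $R_p \cap (A_{\gamma,\theta} \times \theta)$, and $k_p \res A_{\gamma,\theta}$, whose chart at $\tau$ is $(\afr_{p,\tau}|\theta, e_{p,\tau}|\theta)$ for $\tau \in A_{\gamma,\theta}$ and is empty for all other $\tau$.
\end{enumerate}
\end{defn}

Each $p \in \p_\gamma$ is in $\p_\gamma(\theta)$ for all large enough $\theta \in S$. If $\sigma \in A_{\gamma,\theta}$, then $p[\gamma,\theta] \res \sigma = p[\sigma,\theta]$. If $q \le p$, $p \in \p_\gamma(\theta)$, and $q[\gamma,\theta]$ is defined and is a condition, then $q[\gamma,\theta] \le p$.

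\begin{lemma} \label{top}
Suppose that $p \in \p_\gamma$, $K_{c_p} \subseteq \xi$, $X \in \Xcal_\xi$, $X \subseteq \gamma$, and $\xi \in E'_\sigma$ for all $\sigma \in X$. Then adding $X \times \{ \xi \}$ to $R_p$ yields a condition which extends $p$.
\end{lemma}

\begin{proof}
All charts of $p$ lie below $\xi$, so they satisfy Definition \ref{chart}(5) for $\xi$.
\end{proof}

In particular, if $\xi \in E_\tau$ and $p \in \p_\tau(\xi)$, then we can add $A_{\tau,\xi} \times \{ \xi \}$ to $R_p$. We denote the result by $p + \xi$. Note that $\xi \in Z_{p+\xi,\tau}$.

\begin{lemma} \label{trace}
If $N$ is suitable, $\hist_\tau \in N$, and $\theta = N \cap \lambda$, then $\p_\tau \cap N = \p_\tau(\theta)$.
\end{lemma}

\begin{proof}
If $p \in N$, then its support is a subset of $N \cap \tau = A_{\tau,\theta}$, and its nodes and the second coordinates of $R_p$ are less than $\theta$. Conversely, let $p \in \p_\tau(\theta)$. As $N^{<\kappa} \subseteq N$, it suffices to see that the sets $X$ which make up $R_p$ and the values of the charts are in $N$. The former are in $N$ by Theorem \ref{matrix}(3). Each of the latter is in $a^*$ for a small set $a \subseteq \theta$. Then $a \in N$, and $a^* \subseteq N$ by Lemma \ref{star}(3).
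\end{proof}

\section{Preserving Cardinals and Obtaining Universal Models}

Everything that remains depends on the following theorem.

\begin{thm} \label{amalgamation}
Let $\gamma < \lambda^+$, let $r \in \p_\gamma$ be full, and let $\theta \in S$ satisfy $A_{\gamma,\theta} \times \{ \theta \} \subseteq R_r$. Then $r[\gamma,\theta] \in \p_\gamma(\theta)$, and every $v \le r[\gamma,\theta]$ in $\p_\gamma(\theta)$ is compatible with $r$.
\end{thm}

We prove it by induction on $\gamma$ in Section \ref{the proof}. In this section we derive its consequences. The first lemma is also used in that induction.

\begin{lemma} \label{consequences}
Let $\tau < \lambda^+$, and assume that Theorem \ref{amalgamation} holds for $\gamma = \tau$. Let $p \in \p_\tau$.
\begin{enumerate}
\item $\p_\tau$ preserves $\lambda$.
\item If $\zeta \in Z_{p,\tau}$, then $p$ forces that $\zeta$ is reflecting in $\dot\Afr_\tau$.
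\item If $p$ is full, $\zeta \in Z_{p,\tau}$, and $p$ forces that a piece $\bfr$ is an elementary substructure of $\dot\Afr_\tau$, then $\bfr|\zeta \prec \bfr$ and $p[\tau,\zeta]$ forces that $\bfr|\zeta \prec \dot\Afr_\tau$.
\item Let $I \subseteq E'_\tau \cap Z_{p,\tau}$ and $x \subseteq \lambda$ be small. Then there are a full $q \le p$ and a piece $\bfr$ such that $x \subseteq b$, $q$ forces that $\bfr \prec \dot\Afr_\tau$, and $\bfr$ is ready for $(I,Z_{q,\tau})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $N$ is suitable, $\hist_\tau \in N$, and $\zeta = N \cap \lambda$ is in $Z_{p,\tau}$. We claim that $p$ is $(N,\p_\tau)$-generic. Let $D \in N$ be dense and let $r \le p$ be full. By Lemma \ref{trace}, $r[\tau,\zeta] \in N$, so it has an extension $v \in D \cap N$. Then $v \in \p_\tau(\zeta)$, and so $v$ is compatible with $r$. This proves the claim. Hence $p$ forces that $N[\dot G] \cap \lambda = \zeta$, which gives (2).

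For (1), take a condition $p$ and a name for a function from $\kappa$ to $\lambda$. Choose a suitable $N$ containing both of them and $\hist_\tau$, and let $\zeta = N \cap \lambda$. By the claim, $p + \zeta$ forces that the function is bounded by $\zeta$.

(3) By (2) and the use of least witnesses, $p$ forces that $\bfr|\zeta \prec \dot\Afr_\tau$, and so $\bfr|\zeta \prec \bfr$. Let $N$ witness that $\zeta \in E_\tau$. Then $\bfr|\zeta$ and $p[\tau,\zeta]$ are in $N$. If $p[\tau,\zeta]$ did not force the statement, then some extension of it in $N$ would force its negation. But such an extension is compatible with $p$.

(4) By $\kappa$-closure, we can extend $p$ to decide a small elementary substructure $\bfr$ of $\dot\Afr_\tau$ which contains $x \cup I$. By (1) it is a piece, and by (2) the members of $I$ are reflecting in it. Consider $\alpha \in b$, and let $\delta$ be the least member of $I \cup \{ \lambda \}$ above $\alpha$. By $\kappa$-closure it suffices to show that every full $r \le p$ has an extension $q$ such that $Z_{q,\tau}$ meets $(\alpha,\delta)$.

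If $\delta = \lambda$, let $q = r + \zeta$ for a large $\zeta \in E_\tau$. Otherwise, let $N$ witness that $\delta \in E'_\tau$. As $r[\tau,\delta]$ and $E_\tau$ are in $N$, there is $\zeta \in E_\tau \cap N$ above $\alpha$ with $r[\tau,\delta] \in \p_\tau(\zeta)$. Then $r[\tau,\delta] + \zeta$ is in $N$, and so it has a common extension $q$ with $r$.
\end{proof}

\begin{prop} \label{cardinals}
$\p_{\lambda^+}$ preserves all cardinals and forces that $\kappa^{<\kappa} = \kappa$ and $2^\kappa = \lambda^+$.
\end{prop}

\begin{proof}
The forcing is $\kappa$-closed and $\lambda^+$-c.c. Any function from $\kappa$ to $\lambda$ in the extension is added by some $\p_\tau$ with $\tau < \lambda^+$, so $\lambda$ is preserved by Lemma \ref{consequences}(1). The components $k_p$ add $\lambda^+$-many subsets of $\kappa$, and there are only $\lambda^+$-many nice names for such subsets.
\end{proof}

\begin{prop} \label{total}
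For all $\tau < \lambda^+$ and $\alpha < \lambda$, the set of $p \in \p_{\lambda^+}$ with $\alpha \in a_{p,\tau}$ is dense.
\end{prop}

\begin{proof}
Given $p$, apply Lemma \ref{consequences}(4) to $p \res \tau$, $I_{p,\tau}$, and $a_{p,\tau} \cup \{ \alpha \}$, obtaining $q$ and $\bfr$. By Lemma \ref{projection} we may assume that $p \res \tau = q$. Since $q$ forces that both $\afr_{p,\tau}$ and $\bfr$ are elementary substructures of $\dot\Afr_\tau$, we have $\afr_{p,\tau} \prec \bfr$. By Lemmas \ref{back} and \ref{forth}, the chart at $\tau$ extends to a chart $(\bfr,e')$ over some $c' \le c_p$. Replace $c_p$ by $c'$ and the chart at $\tau$ by $(\bfr,e')$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $G$ be generic for $\p_{\lambda^+}$, and work in $V[G]$. The cardinal arithmetic is given by Proposition \ref{cardinals}. Taking unions over the conditions $c_p$ for $p \in G$, we obtain a tree order $\lhd$ on a set of nodes, a set of points, and for each node $t$ a complete type $\Gamma_t$ in the points of the nodes $s \unlhd t$. If $s \lhd t$, then $s < t$ and $\Gamma_s \subseteq \Gamma_t$.

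Let $T$ be a complete theory with infinite models in a small language $\Lcal$. After replacing functions and constants by their graphs and renaming the symbols, we may assume that $\Lcal \subseteq \Lcal_\nu \setminus \{ < \}$ for some $\nu < \kappa$. Let $K$ be the set of nodes $t$ such that $\Gamma_t$ is an $\Lcal_\nu$-type containing $T$. This set is downwards closed.

Fix a $\lambda^+$-saturated model $\mathfrak{C}$ of $T$. By recursion on $t \in K$, we assign elements $j(u) \in \mathfrak{C}$ to the points $u$ of $t$ so that $j$ realizes $\Gamma_t \res \Lcal$. At stage $t$, the predecessors of $t$ form a chain, so the values already given to their points realize the corresponding restriction of $\Gamma_t \res \Lcal$. Hence saturation lets us continue. Let $U \prec \mathfrak{C}$ have size $\lambda$ and contain the range of $j$.

To show that $U$ is universal, it suffices to consider a model $M$ of $T$ with universe $\lambda$. Expand $M$ to an $\Lcal_\nu$-structure in which $<$ is the usual order. This expansion is $\Afr_\tau = \dot\Afr_\tau^G$ for some $\tau$. By Proposition \ref{total}, for each $\alpha < \lambda$ we can choose a point $u_\alpha$ such that $e_{p,\tau}(u_\alpha) = \alpha$ for some $p \in G$. Given $\alpha_0,\ldots,\alpha_n$, choose one $p \in G$ which works for all of them, and let $t$ be the largest of their nodes. We have $\afr_{p,\tau} \prec \Afr_\tau$ and $\afr_{p,\tau} \prec \afr_{p,\tau}^*$. So by Definition \ref{chart}(2), the restriction of $\Gamma_t$ to $u_{\alpha_0},\ldots,u_{\alpha_n}$ is the type of $\alpha_0,\ldots,\alpha_n$ in $\Afr_\tau$. In particular $t \in K$. It follows that $\alpha \mapsto j(u_\alpha)$ is an elementary embedding of $M$ into $U$.
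\end{proof}

\begin{cor} \label{applications}
The following hold in the extension by $\p_{\lambda^+}$.
\begin{enumerate}
\item Let $T$ be a theory in a small language which has infinite models and the joint embedding property. Then $T$ has a model of size $\lambda$ into which all of its models of size at most $\lambda$ embed. This applies to groups, nontrivial Boolean algebras, partial orders, and ordered fields.
\item There is a compact Hausdorff space of weight $\lambda$ which maps continuously onto every nonempty compact Hausdorff space of weight at most $\lambda$.
\item There is a Banach space of density $\lambda$ which contains an isometric copy of every Banach space of density at most $\lambda$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The theory $T$ has at most $2^{<\kappa} = \kappa$ completions. For each one, take its universal model of size $\lambda$ or its unique finite model. By joint embedding and compactness, all of these embed into one model of $T$ of size $\lambda$.

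(2) Let $Y$ be the Stone space of the Boolean algebra given by (1). A nonempty compact Hausdorff space of weight at most $\lambda$ is a continuous image of a closed subset of $2^\lambda$. The clopen algebra of that subset embeds into the clopen algebra of $Y$, so the subset is a continuous image of $Y$.

(3) A Banach space of density at most $\lambda$ embeds isometrically into $C(B)$, where $B$ is its dual ball with the weak$^*$ topology. As $B$ has weight at most $\lambda$, it is a continuous image of $Y$. So $C(B)$ embeds isometrically into $C(Y)$.
\end{proof}

\section{The Amalgamation} \label{the proof}

\begin{proof}[Proof of Theorem \ref{amalgamation}]
The proof is by induction on $\gamma$, so Lemma \ref{consequences} is available for all $\tau < \gamma$. For $\sigma < \gamma$, write $(\afr^\sigma,e^\sigma)$ for the chart of $r$ at $\sigma$, write $C^\sigma$ for its chain of nodes, and let $I^\sigma = I_{r,\sigma}$.

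\bigskip

\textbf{Claim A:} Let $\sigma < \gamma$ and $\xi \in Z_{r,\sigma}$. Then $\afr^\sigma|\xi \prec \afr^\sigma$, and any $q \le r[\sigma,\xi]$ in $\p_\sigma$ forces that $\afr^\sigma|\xi \prec \dot\Afr_\sigma$. If moreover $\xi \in I^\sigma$, then $(\afr^\sigma|\xi, e^\sigma|\xi)$ is a $(g_\sigma, I^\sigma \cap \xi, Z_{q,\sigma})$-chart over $c_q$.

\emph{Proof:} Apply Lemma \ref{consequences}(3) to the full condition $r \res \sigma$. For the last statement, use Lemma \ref{chart facts}(3) and the inclusion $Z_{r,\sigma} \cap \xi \subseteq Z_{q,\sigma}$.

\bigskip

By Lemma \ref{matrix facts}(2), the set $R_r \cap (A_{\gamma,\theta} \times \theta)$ has the form required by Definition \ref{iteration}(2). For $\sigma \in A_{\gamma,\theta}$ we have $\theta \in I^\sigma$ and $r[\gamma,\theta] \res \sigma = r[\sigma,\theta]$. So Claim A shows that $r[\gamma,\theta]$ is a condition, and it is clearly in $\p_\gamma(\theta)$.

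Fix $v \le r[\gamma,\theta]$ in $\p_\gamma(\theta)$. For $\xi < \lambda$ and $\sigma < \gamma$, define
$$
Y_\xi = \{ \tau \in A_{\gamma,\xi} : \xi \in I^\tau \}, \qquad J_\sigma = \{ \delta \ge \theta : \sigma \in Y_\delta \}.
$$
Since $I^\tau \subseteq Z_{r,\tau}$, the set $Y_\xi$ is an initial segment of $A_{\gamma,\xi}$, and so $Y_\xi \in \Xcal_\xi$. Also $Y_\theta = A_{\gamma,\theta}$, and $J_\sigma$ is a final segment of $I^\sigma$. We say that $\sigma$ is \emph{awake at $\xi$} if $J_\sigma \cap \xi \ne \emptyset$. We say that $\sigma$ \emph{owns} a node $t$ if $t \in C^\sigma$ and $\sigma$ is awake at $t$.

\bigskip

\textbf{Claim B:} No node has two owners.

\emph{Proof:} Suppose that $\sigma < \tau$ both own $t$. Let $\delta < t$ be the larger of $\min(J_\sigma)$ and $\min(J_\tau)$. Both $\sigma$ and $\tau$ are in $A_{\gamma,\delta}$, so $\sigma \in A_{\tau,\delta}$. By Lemma \ref{matrix facts}(3), $g_\sigma \res \delta \ne g_\tau \res \delta$. On the other hand, $\delta$ is in $I^\sigma$ or $I^\tau$, and the corresponding chain has an exit node for $\delta$ at or below $t$. So $\ell_t$ has length at least $\delta$. This is impossible, because $\ell_t$ is an initial segment of both $g_\sigma$ and $g_\tau$.

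\bigskip

Fix a small set $\Xi \subseteq [\theta,\lambda)$ which contains $\theta$ and all ordinals above $\theta$ of the following kinds: the nodes of $c_r$, the members of the sets $I^\sigma$, and one chosen witness $\zeta \in Z_{r,\sigma}$ for each instance of Definition \ref{chart}(3) in each chart of $r$.

We construct a descending sequence $\langle w_\xi : \theta < \xi \le \lambda \rangle$ of extensions of $v$. Along with $w_\xi$, we have a piece $\bfr^\sigma$ for each $\sigma$ which is awake at $\xi$. We maintain the following for $w = w_\xi$.
\begin{enumerate}[(i)]
\item $K_{c_w} \subseteq \xi$, $R_w \subseteq \gamma \times \xi$, and $c_w \le c_r|\xi$.
\item Every coordinate in the support of $w$ is awake at $\xi$.
\end{enumerate}
For every $\sigma$ which is awake at $\xi$:
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item $\afr^\sigma_{<\xi} \prec \afr_{w,\sigma}$, $e^\sigma|\xi \subseteq e_{w,\sigma}$, $k_r \res \{ \sigma \} \subseteq k_w$, and $I^\sigma \cap \xi \subseteq I_{w,\sigma}$. Every member of $I_{w,\sigma}$ is at or below a member of $J_\sigma \cap \xi$.
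\item If $t \in C^\sigma \setminus \xi$, then all values of $e_{w,\sigma}$ are less than $e^\sigma(d_t)$, and all nodes in its chain are $\sqsubset t$.
\item $b^\sigma \subseteq \xi$, $\afr_{w,\sigma} \prec \bfr^\sigma$, the condition $w \res \sigma$ forces that $\bfr^\sigma \prec \dot\Afr_\sigma$, and $\bfr^\sigma$ is ready for $(I_{w,\sigma}, Z_{w,\sigma} \cap \xi)$.
\item If $\zeta \in \Xi \cap Z_{r,\sigma}$ and $\min(J_\sigma) \le \zeta < \xi$, then $\afr^\sigma|\zeta \prec \bfr^\sigma$.
\end{enumerate}

If $\xi \notin \Xi$, then we let $w_{\xi+1} = w_\xi$ and keep the pieces. So the sequence takes only a small set of values, and at a limit $\xi$ we can let $w_\xi$ be the union given by Lemma \ref{closed}. This preserves (i)--(iv). If $J_\sigma$ is unbounded in $\xi$, let $\bfr^\sigma = \afr_{w_\xi,\sigma}$. Then (v) holds because the piece of a chart is ready, and (vi) follows from (iii) and Claim A. Suppose that $J_\sigma \cap \xi$ is bounded in $\xi$. In the construction below, $I_{w,\sigma}$ changes only at stages in $J_\sigma$, and at all other stages $\bfr^\sigma$ is kept or elementarily extended. So on a final segment of $\xi$ the set $I_{w,\sigma}$ is constant and the pieces form an elementary chain. Their union satisfies (v) and (vi).

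Now let $\xi \in \Xi$. We produce $w_{\xi+1}$ in four steps, writing $w$ for the current condition.

\bigskip

\textbf{Step 1: Waking coordinates.} If $\xi = \theta$, let $w = v$. Otherwise start with $w_\xi$. For each $\sigma \in Y_\xi$ which is not awake at $\xi$, put in the chart $(\afr^\sigma|\xi, e^\sigma|\xi)$ and add $k_r \res \{ \sigma \}$ to $k_w$. Add $R_r \cap (Y_\xi \times \xi)$ to $R_w$. This set has the correct form by Lemma \ref{matrix facts}(2), and by (iii) it adds nothing at the coordinates which are already awake.

Using (i), (iii), and Claim A, we see by induction on the coordinates that $w$ is a condition and that
\begin{equation} \tag{$*$}
w \res \sigma \le r[\sigma,\xi] \quad \text{whenever } \sigma \in A_{\gamma,\xi} \text{ and } \xi \in Z_{r,\sigma}.
\end{equation}
Here we use that $A_{\sigma,\xi} \subseteq Y_\xi$ for any such $\sigma$. The support of $w$ is a subset of $A_{\gamma,\xi}$.

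\bigskip

\textbf{Step 2: Deciding a structure.} Suppose that some $\tau \notin Y_\xi$ is awake at $\xi$ and satisfies $\xi \in Z_{r,\tau}$. If there is none, skip this step. We have $A_{\gamma,\xi} \cap \tau = A_{\tau,\xi} \subseteq Y_\xi$. So $\tau$ is the least member of $A_{\gamma,\xi} \setminus Y_\xi$, and in particular it is unique. Also $w \res \tau \in \p_\tau(\xi)$.

Apply Lemma \ref{consequences}(4) to the condition $(w \res \tau) + \xi$, the set $I_{w,\tau}$, and $x = b^\tau \cup (a^\tau \cap \xi)$, obtaining $q$ and $\bfr$. By the inductive hypothesis, $q[\tau,\xi]$ is in $\p_\tau(\xi)$, and it extends $w \res \tau$. Use Lemma \ref{projection} to extend $w$ so that $w \res \tau = q[\tau,\xi]$. Apart from $c_w$, this affects only coordinates in $Y_\xi$.

By Lemma \ref{consequences}(3), $w \res \tau$ forces that $\bfr|\xi \prec \dot\Afr_\tau$. It forces the same about $\bfr^\tau$ by (v), and about $\afr^\tau|\xi$ by $(*)$ and Claim A. So both of these are elementary substructures of $\bfr|\xi$. Replace $\bfr^\tau$ by $\bfr|\xi$. Note that this piece is ready for $(I_{w,\tau}, (Z_{w,\tau} \cap \xi) \cup \{ \xi \})$. For a witness in $Z_{q,\tau}$ which is less than $\xi$ is in $Z_{w,\tau}$, and any other witness can be replaced by $\xi$.

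\bigskip

\textbf{Step 3: Adding the side condition.} Add $Y_\xi \times \{ \xi \}$ to $R_w$, using Lemma \ref{top}. If Step 2 was carried out, then $\xi$ is now in $Z_{w,\tau}$. For all $\sigma \in Y_\xi$, let $\bfr^\sigma = \afr_{w,\sigma}$.

Consider $\sigma \in Y_\xi$. The chart of $w$ at $\sigma$ lies below $\xi$, and any $t \in C^\sigma \setminus \xi$ is at or above the exit node for $\xi$. So (iv) holds at $\sigma$. The charts of $w$ at the other coordinates have not changed. Therefore (i)--(vi) now hold for $\xi + 1$, except that if $\xi$ is a node of $c_r$, then it has not yet been included in $c_w$ or in the chart of its owner. We still have $K_{c_w} \subseteq \xi$ and $b^\sigma \subseteq \xi$ for all $\sigma$.

\bigskip

\textbf{Step 4: Adding a node.} If $\xi \notin K_{c_r}$, we are done. Suppose that $t = \xi$ is in $K_{c_r}$. By Lemma \ref{chart facts}(1), if $\sigma$ is awake at $t+1$ and $t \in C^\sigma$, then $t \notin J_\sigma$ and so $\sigma$ owns $t$. If $t$ has no owner, apply Lemma \ref{C amalgamation} to $c_r|(t+1)$, the set $K_{c_r} \cap t$, and $c_w$, and replace $c_w$ by the result.

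Suppose that $t$ has an owner $\sigma$, which is unique by Claim B. Let $(\afr,e)$ be the chart of $w$ at $\sigma$. Let $\bfr = \bfr^\sigma$, $I = I_{w,\sigma}$, and $d = e^\sigma(d_t)$. We are going to copy the type of $t$ from $\bfr^*$. Claims C, D, and E prepare for this and carry it out.

\bigskip

\textbf{Claim C:} $\afr^\sigma_{<t+1} \prec \bfr$, and $d$ is a reflecting element of $\bfr^*$. Every member of $I$ is at most $d$, and if $d$ is an ordinal then $d \in I$.

\emph{Proof:} Let $\delta_0 = \min(J_\sigma)$, which is less than $t$. By Lemma \ref{chart facts}(1), the values of $e^\sigma$ at $t$ are at least $\delta_0$. So for any such value $\alpha$ which is an ordinal, there is $\zeta \in \Xi \cap Z_{r,\sigma}$ with $\delta_0 \le \alpha < \zeta \le t$. Thus every finite tuple from $\afr^\sigma_{<t+1}$ lies either in $\afr^\sigma_{<t}$ or in $\afr^\sigma|\zeta$ for such a $\zeta$. Each of these pieces is an elementary substructure of $\afr^\sigma$, and also of $\bfr$ by (iii), (v), and (vi). As $\afr^\sigma_{<t+1} \prec \afr^\sigma$, it follows that $\afr^\sigma_{<t+1} \prec \bfr$.

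Since $d \ge \delta_0 > 0$, the element $d$ is reflecting in $(\afr^\sigma)^*$. It lies in $(a^\sigma_{<t+1})^*$, so it is reflecting in $\bfr^*$. Each member of $I$ is at or below some $\delta \in J_\sigma \cap t$, and $\delta \le d$ by Lemma \ref{chart facts}(1). If $d$ is an ordinal, then $d \in I^\sigma \cap t \subseteq I$.

\bigskip

Let $\bfr_0 = \bfr|d$. By (iv), (v), and Lemma \ref{star facts}(3), we have $\afr \prec \bfr_0 \prec \bfr$, and $\bfr_0$ is ready for $(I,Z_{w,\sigma})$.

\bigskip

\textbf{Claim D:} There are $c' \le c_w$ with $K_{c'} \subseteq t$ and a full chart $(\bfr_0,e_0)$ over $c'$ such that $e \subseteq e_0$, all values of $e_0$ are less than $d$, and all nodes in $C_{e_0}$ are $\sqsubset t$.

\emph{Proof:} First assume that $d$ is an ordinal. Apply Lemma \ref{back} and then Lemma \ref{forth}. Since $b_0 \subseteq d$ and $d \in I$, the values of $e_0$ and the nodes in $C_{e_0}$ are less than $d$. As $t$ is the exit node for $d$ in $C^\sigma$, we have $\beta_t = d$ and $\ell_t = g_\sigma \res d$. So these nodes are $\sqsubset t$.

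Now assume that $d$ is not an ordinal. By Lemma \ref{chart facts}(2) and (iii), $d \in a^*$, and so $d$ is reflecting in $\afr^*$. By (iv) and Lemma \ref{back}, we can make $(\afr,e)$ full while keeping its values below $d$ and its nodes $\sqsubset t$. The set $a$ is cofinal in $b_0$, because an ordinal above every member of $a$ is above $d$. Now apply Lemma \ref{forth}, including its last sentence. In both cases $K_{c'} = K_{c_w} \cup C_{e_0} \subseteq t$.

\bigskip

If $t$ is the largest member of $C^\sigma$, let $\bfr_1 = \bfr$. Otherwise, let $t'$ be the next member of $C^\sigma$, let $d' = e^\sigma(d_{t'})$, and let $\bfr_1 = \bfr|d'$. If $d'$ is an ordinal, then $d' = \beta_{t'} > t$, and so $\bfr_1 = \bfr$. If it is not, then $d' \in (a^\sigma_{<t+1})^*$, and so $d'$ is reflecting in $\bfr^*$. In every case $\bfr_1 \prec \bfr$, and both $\bfr_0$ and $\afr^\sigma_{<t+1}$ are elementary substructures of $\bfr_1$.

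Extend $e_0$ to a function $e_1$ as follows. Give the points of $t$ in $P_{c_r}$ their values under $e^\sigma$, and assign the members of $b_1 \setminus b_0$ to other points of $t$. Let $c''$ be obtained from $c'$ by adding the node $t$ with these points. Its predecessors are the members of $C_{e_0}$, and its type is the one realized by $e_1$ in $\bfr_1^*$.

\bigskip

\textbf{Claim E:} $c''$ is a condition which extends $c'$ and $c_r|(t+1)$, and $(\bfr_1,e_1)$ is a $(g_\sigma,I,Z_{w,\sigma})$-chart over $c''$.

\emph{Proof:} The chart $(\bfr_0,e_0)$ is full and $\bfr_0^* \prec \bfr_1^*$, so the new type extends the types of the predecessors of $t$. The values of $e_0$ are less than $d$, the values at $t$ are at least $d$, and $d$ is reflecting. Together with Claim D, this shows that $c''$ is a condition.

Since $r$ is full, the predecessors of $t$ in $c_r$ are the members of $C^\sigma \cap t$, and the domain of $e^\sigma|(t+1)$ is $P^t_{c_r}$. This function is a subset of $e_1$. It realizes $\Gamma^{c_r}_t$ in $(\afr^\sigma_{<t+1})^*$, and hence in $\bfr_1^*$. So $c'' \le c_r|(t+1)$.

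Clauses (1) and (2) of Definition \ref{chart} are clear. The ordinal values at $t$ are in $b$, and $\bfr$ is ready for $(I, Z_{w,\sigma} \cap (t+1))$, which gives (3). Clause (4) follows from Claim C and the same clause for $r$. For (5), let $\delta \in I$, so that $\delta \le d$. If $\delta = d$, then $t$ is an exit node for $\delta$. If $\delta < d$, then $b \not\subseteq \delta$ because $d \in b^*$. So $\delta \in b$ by readiness, and hence $\delta \in b_0$. Then $C_{e_0}$ has an exit node for $\delta$.

\bigskip

Replace $c_w$ by $c''$ and the chart at $\sigma$ by $(\bfr_1,e_1)$. By Claim E and (v), the result is a condition extending $w$, and we let it be $w_{\xi+1}$. Statements (i)--(iii), (v), and (vi) hold for $\xi+1$ by construction. For (iv) at $\sigma$, suppose that $t'$ exists. The values of $e_1$ are values of $e_0$, values of $e^\sigma$ at $t$, or members of $b_1$, so they are less than $d'$. The nodes of its chain are at or below $t$, and $t \sqsubset t'$. At the other coordinates the charts are unchanged. This finishes the construction.

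\bigskip

Let $w = w_\lambda$. By (i), $c_w \le c_r$. At a coordinate which is awake at $\lambda$, (iii) says that the chart, the set $I$, and the value of $k$ in $w$ extend those in $r$. By (ii), the other coordinates are not in the support of $w$. Define $w'$ to have components $c_w$, $R_w \cup R_r$, and $k_w \cup k_r$, with the charts of $w$ at the awake coordinates and the charts of $r$ at all others. At each coordinate, $w'$ has the chart and the set $I$ of $w$ or of $r$. So by induction on $\tau \le \gamma$, $w' \res \tau$ is a condition which extends $w \res \tau$ and $r \res \tau$. Thus $w'$ is a common extension of $v$ and $r$.
\end{proof}

Our iteration has length $\kappa^{++}$ because the matrix of Theorem \ref{matrix} does. We do not know whether the conclusion of the Main Theorem is consistent with $2^\kappa > \kappa^{++}$, or with $2^{<\kappa} = \kappa^+$. The method also says nothing about successors of singular cardinals.

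\appendix
\section{A Family of Sets for Side Conditions}

This appendix contains the proof of Theorem \ref{matrix}. The construction is a variant of the one behind the function $\rho$ of a square sequence (\cite[Chapter 7]{walks}). The argument for (3) is the one from \cite{mitchell} used in the appendix of \cite{krueger}.

Let $\langle D_\tau : \tau < \lambda^+ \text{ limit} \rangle$ witness $\Box_\lambda$. Thus $D_\tau$ is club in $\tau$, it has order type at most $\lambda$, and $D_\beta = D_\tau \cap \beta$ for every limit point $\beta < \tau$ of $D_\tau$.

\begin{defn}
For $\nu < \lambda$, define $F_\nu(\tau) \subseteq \tau$ by recursion on $\tau < \lambda^+$. Let $F_\nu(0) = \emptyset$ and $F_\nu(\tau+1) = F_\nu(\tau) \cup \{ \tau \}$. For a limit $\tau$, call $\sigma \in D_\tau$ \emph{$\nu$-admitted} if $\ot(D_\tau \cap \sigma) \le \nu$ and $\sigma' \in F_\nu(\sigma'')$ for all $\sigma' < \sigma''$ in $D_\tau \cap (\sigma+1)$. Let $F_\nu(\tau)$ be the union of the sets $F_\nu(\sigma) \cup \{ \sigma \}$ over the $\nu$-admitted $\sigma \in D_\tau$. Finally, let $A_{\tau,\xi} = \bigcup_{\nu < \xi} F_\nu(\tau)$.
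\end{defn}

\begin{lemma} \label{F}
\begin{enumerate}
\item The sets $F_\nu(\tau)$ have size at most $\kappa$, increase with $\nu$, and have union $\tau$.
\item If $\sigma \in F_\nu(\tau)$, then $F_\nu(\sigma) = F_\nu(\tau) \cap \sigma$.
\item If $\beta < \tau$ is a limit point of $D_\tau$, then $F_\nu(\beta) = F_\nu(\tau) \cap \beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\tau$, and only the limit case needs attention. The $\nu$-admitted ordinals form an initial segment of $D_\tau$ of size at most $\kappa$ which grows with $\nu$. Each $\sigma \in D_\tau$ is $\nu$-admitted for large enough $\nu$, since $|D_\tau \cap \sigma| \le \kappa$. This gives (1). By the inductive hypothesis, the sets $F_\nu(\sigma) \cup \{ \sigma \}$ for $\nu$-admitted $\sigma$ end-extend one another, which gives (2).

For (3), a member of $D_\beta = D_\tau \cap \beta$ is $\nu$-admitted for $\beta$ iff it is $\nu$-admitted for $\tau$. If some member is not, then $F_\nu(\tau) = F_\nu(\beta)$. Otherwise $F_\nu(\beta)$ is an initial segment of $F_\nu(\tau)$ which is cofinal in $\beta$.
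\end{proof}

Statements (1) and (2) of Theorem \ref{matrix} follow at once.

\begin{lemma} \label{limits}
If $\beta \le \tau$ is a limit ordinal and $A_{\tau,\xi} \cap \beta$ is cofinal in $\beta$, then $A_{\tau,\xi} \cap \beta = A_{\beta,\xi}$.
\end{lemma}

\begin{proof}
We use induction on $\tau$. The cases where $\tau = \beta$ or $\tau$ is a successor are immediate. If $\beta$ is a limit point of $D_\tau$, use Lemma \ref{F}(3). Otherwise let $\sigma = \min(D_\tau \setminus \beta)$. For some $\nu < \xi$, the set $F_\nu(\tau)$ has a member above every element of $D_\tau \cap \beta$ and below $\beta$. Hence some member of $D_\tau \setminus \beta$ is $\nu$-admitted, and so $\sigma$ is. Then $\sigma \in A_{\tau,\xi}$, so $A_{\tau,\xi} \cap \beta = A_{\sigma,\xi} \cap \beta$. Now apply the inductive hypothesis to $\sigma$.
\end{proof}

\begin{prop}
Statement (3) of Theorem \ref{matrix} holds.
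\end{prop}

\begin{proof}
By elementarity, we may assume that the square sequence used to define $\vec A$ is in $N$. Let $X \in \Xcal_\xi$ be a nonempty subset of $N \cap \tau$. If $X$ has a largest member $\sigma$, then $X = A_{\sigma,\xi} \cup \{ \sigma \} \in N$.

Otherwise let $\beta = \sup(X)$, so that $\beta \le \tau$ and $X = A_{\beta,\xi}$ by Lemma \ref{limits}. Let $\alpha$ be the least ordinal in $N$ with $\alpha \ge \beta$. If $\alpha = \beta$, then $X \in N$. Suppose that $\alpha > \beta$. Then $N \cap \alpha$ is a cofinal subset of $\beta$, so by elementarity $\alpha$ is a limit ordinal and $\beta$ is a limit point of $D_\alpha$. By Lemma \ref{F}(3), $X = A_{\alpha,\xi} \cap \beta$. But $A_{\alpha,\xi}$ is a member of $N$ of size at most $\kappa$, so $A_{\alpha,\xi} \subseteq N \cap \alpha \subseteq \beta$. Hence $X = A_{\alpha,\xi} \in N$.
\end{proof}

\end{document}
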